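# Directed Reachability in $n^{2/5+o(1)}$ Semi-Streaming Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies directed reachability in the semi-streaming model, where an algorithm scans the edges of an $n$-vertex graph repeatedly and stores only $\tilde O(n)$ words. The best bound known to us is $n^{1/2+o(1)}$ passes, and it has been open whether the exponent $1/2$ can be lowered.

We lower it to $2/5$. The algorithm shares an idea with incremental topological ordering with predictions. Rough counts of ancestors and descendants split a graph into subproblems in which every vertex has few relatives, and on these a construction that is normally too expensive becomes affordable. The same pass bound holds for strongly connected components, topological ordering and reachability trees. As a consequence, maximum bipartite matching takes $n^{7/10+o(1)}$ passes, down from $n^{3/4+o(1)}$.

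## 1 Introduction

A long line of work asks which graph problems can be solved when the vertices fit in memory but the edges do not. In the *semi-streaming* model [FKM+05], an algorithm reads the edge list in passes and keeps $\tilde O(n)$ words between reads. Undirected connectivity takes a single pass. Directed graphs are far less well understood.

This paper focuses on **directed reachability**: given a source $s$, find all vertices that $s$ can reach. Breadth-first search advances one hop per pass, so it may need $n-1$ passes. The goal is an algorithm with a small **pass complexity**.

The known improvement adds *shortcuts*, which are extra edges that preserve reachability and shorten paths. Building on Fineman [Fin18], Jambulapati, Liu and Sidford [JLS19] gave a parallel construction of $\tilde O(n)$ shortcuts that leaves paths of $n^{1/2+o(1)}$ hops. It yields a semi-streaming algorithm with $n^{1/2+o(1)}$ passes; see Assadi et al. [AJJ+22]. On the other side, $\Omega(\log n/\log\log n)$ passes are necessary [GO16].

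Better shortcuts exist. Kogan and Parter [KP22] showed that $\tilde O(n)$ of them can bring all paths down to $\tilde O(n^{1/3})$ hops. However, their construction covers the graph by chains and searches from about $n^{1/3}$ of them. Run directly in $\tilde O(n)$ space, these searches cost more passes than the shortcuts save. The question is whether some semi-streaming algorithm can use $n^{1/2-\Omega(1)}$ passes.

In this paper, we show that one can. Our approach resembles the work of McCauley, Moseley, Niaparast and Singh [MMNS24] on incremental topological ordering. They group vertices by predicted numbers of ancestors and descendants, so that each vertex has only $O(\eta)$ relatives within its group, where $\eta$ is the prediction error. They then reanalyze worst-case algorithms in terms of $\eta$. We similarly localize the construction of Kogan and Parter. No outside predictions are needed, because the algorithm estimates the counts itself.

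### 1.1 Our Contributions

**Main Result.** For every integer $1\le\mu\le n$, we give a randomized algorithm that computes a shortcut set, and hence solves reachability, with

$$\tilde O(\mu n)\text{ space}\qquad\text{and}\qquad (n/\mu)^{2/5}\cdot n^{O(1/\log\log n)}\text{ passes}$$

(Theorem 4.7). For $\mu=1$, it has the following consequences.

- **Reachability and ordering.** Single-source reachability, strongly connected components and their topological order take $n^{2/5+o(1)}$ passes.
- **Paths.** A reachability tree made of input edges takes $n^{2/5+o(1)}$ passes.
- **Matching.** A maximum bipartite matching takes $n^{7/10+o(1)}$ passes. The best earlier bound known to us is $n^{3/4+o(1)}$ [AJJ+22].

**Local Shortcutting.** Suppose every vertex of a DAG has at most $\eta=\ell^3$ ancestors and descendants. We show how to shorten all paths by a constant factor, up to an additive $\ell$, in $\tilde O(\ell^2)$ passes and $\tilde O(n)$ space. The pass bound does not depend polynomially on $n$.

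**Decomposition by Counts.** Repeatedly grouping vertices by estimated counts produces such DAGs, and cuts a path into about $\sqrt{n/\eta}$ pieces. Each piece contributes $O(\ell)$ additive hops. The total number of passes is therefore about $\ell\sqrt{n/\ell^3}+\ell^2$, which is $n^{2/5}$ at $\ell=n^{1/5}$.

### 1.2 Related Work

Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak [ABPS26] obtain parallel depth below $\sqrt n$ with near-linear work on graphs that are not sparse. They also strengthen the pivot recursion on small subproblems. Their algorithm uses memory that grows with the number of edges, so it is not a semi-streaming algorithm.

Several of our ingredients are known, and we include proofs of the forms we need.

- Classifying vertices by their numbers of *sampled* ancestors and descendants is due to Bernstein and Chechik [BC18]. The recursive refinement and the bound on the number of pieces (Lemmas 4.4 and 4.5) follow [JLS19].
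- Joining sampled vertices to sampled chains is the idea of [KP22]. Sampling paths by counting them appears in distributed matching and flow algorithms [LPP15, HHS23].
- The reduction to DAGs of small depth follows Haeupler, Jiang and Saranurak [HJS26]. It uses a directed low-diameter decomposition in the style of [BNW22], with the random radii and priorities of [CKR05].

The new parts are Local Shortcutting, including its small-space chain packing, and its combination with the decomposition.

### 1.3 Organization

Section 2 sets up the model. Section 3 presents Local Shortcutting, and Section 4 extends it to all directed graphs. Section 5 gives the applications. Three proofs are deferred to Appendix A.

## 2 Model and Definitions

**Directed Graphs.** Write $u\preceq v$ if there is a path from $u$ to $v$. Then $u$ is an ***ancestor*** of $v$, and $v$ is a ***descendant*** of $u$. This includes the case $u=v$. A DAG is ***$\eta$-local*** if every vertex has at most $\eta$ ancestors and at most $\eta$ descendants.

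Distances count edges. The ***depth*** of a graph is the largest distance over all pairs $u\preceq v$. A ***shortcut*** is an edge $(u,v)$ with $u\ne v$ and $u\preceq v$. A ***chain*** is a sequence of distinct vertices, each reaching the next. A vertex set is ***convex*** if it contains every path whose two ends it contains.

**Streaming Model.** The input $G$ has vertices $1,\dots,n$ and at most $n^2$ edges, which arrive in arbitrary order. Parallel edges are allowed. Space is measured in words of $O(\log n)$ bits, and $\tilde O$ hides factors polylogarithmic in $n$.

One pass over $G$ also scans any graph obtained from it by adding stored edges, and by discarding edges or renaming endpoints according to stored tables. Every graph used in Sections 3 and 4 has at most $n$ vertices and fewer than $M=n^3$ edges. By keeping an old and a new table at each vertex, we can propagate information exactly $t$ hops in $t$ passes.

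**Parameters.** We assume that $n$ is large, and we let $c$ be a large constant. "With high probability" means with failure probability $n^{-c'}$, where $c'$ can be made as large as needed by increasing $c$. We take a union bound over polynomially many such events, and abort if the space bound is exceeded.

Throughout, $\ell$ is the least multiple of $64$ that is at least $\max\{(n/\mu)^{1/5},\log^2 n\}$, and
$$\eta=\mu\ell^3 .$$

## 3 Local Shortcutting

In this section the input is an $\eta$-local DAG $F$. We call the algorithm **Local**.

### 3.1 Algorithm Description

A ***window*** is a path of $F$ with exactly $\ell$ vertices. Windows that use different parallel edges count as different. There are fewer than $M^\ell$ windows.

**Packing chains.** The algorithm keeps a set $U$ of *uncovered* vertices, which initially contains all vertices. For a window $P$ and a vertex $v\in U$, define
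$$w(P)=M^{8|P\cap U|},\qquad W(v)=\sum_{P\ni v}w(P).$$

There is one iteration for each threshold $T=M^{9\ell},M^{9\ell}/2,M^{9\ell}/4,\dots$ with $T\ge M^{4\ell}$. In an iteration, each window $P$ is drawn a Poisson number of times with mean $(c\ln n)\,w(P)/T$, independently of the others. The uncovered vertices of each drawn window are stored, in path order, as a chain. They leave $U$ at the end of the iteration. The packing maintains the following invariant.

**Invariant 3.1.** *At the start of the iteration with threshold $T$, every $v\in U$ has $W(v)\le T$.*

**Shortcuts along chains.** In each chain $C$, add shortcuts from all earlier vertices to the middle vertex, and from the middle vertex to all later ones. Recurse on both sides. This standard construction uses $O(|C|\log|C|)$ shortcuts and joins any two vertices of $C$, in order, by at most two hops.

**Shortcuts to and from chains.** The *front* of a chain $C$ consists of its first $\lfloor|C|/2\rfloor$ vertices, and the rest is its *back*. Make each vertex a *terminal* independently with probability $(c\ln n)/\ell$. Then run $\ell$ batches, each as follows.

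1. Activate each chain independently with probability $(c\ln n)/\ell^2$.
2. In $\ell$ passes, compute a table at every vertex $v$. For each active chain, it records the earliest front vertex that $v$ reaches within $\ell$ hops. It also records the latest back vertex that reaches $v$ within $\ell$ hops. Entries that do not exist are omitted.
3. At each terminal, store the shortcuts that correspond to its entries. Discard all tables.

### 3.2 Analysis

We first show that the chains are long, overlap little, and cover most of every window.

**Lemma 3.2.** *With high probability, Invariant 3.1 holds throughout, and:*

*(a) every chain has at least $\ell/4$ vertices;*

*(b) every vertex lies on $O(\log n)$ chains;*

*(c) at the end, every window has more than $\ell/2$ covered vertices.*

*Proof.* Initially $W(v)\le M^\ell M^{8\ell}$, so the invariant holds. Suppose it holds at threshold $T$. The number of drawn windows through a vertex $v\in U$ is Poisson with mean $(c\ln n)W(v)/T$. If $W(v)>T/2$, then $v$ becomes covered except with probability $n^{-c/2}$. Weights never increase, so the invariant holds at threshold $T/2$.

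The same mean is at most $c\ln n$, so $v$ joins $O(\log n)$ chains in this iteration with high probability. A covered vertex joins no later chain, which gives (b).

Windows with fewer than $\ell/4$ uncovered vertices have total weight at most $M^{3\ell}$. Since $T\ge M^{4\ell}$, an iteration draws one of them with probability at most $(c\ln n)M^{-\ell}$. This gives (a).

After the last iteration, every $v\in U$ has $W(v)<M^{4\ell}$. A window with at least $\ell/2$ uncovered vertices would have weight at least $M^{4\ell}$, so there is none. This gives (c). ∎

There are exponentially many windows, but they can be drawn without listing them. The proof is in Appendix A.

**Lemma 3.3.** *The packing can be carried out, with high probability, in $\tilde O(\ell^2)$ passes and $\tilde O(n)$ space.*

Locality is used only in the next lemma. A vertex might touch many chains at their last vertices, which is why we treat fronts and backs separately.

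**Lemma 3.4.** *With high probability, every table has $\tilde O(\mu)$ entries, and Local stores $\tilde O(\mu n)$ shortcuts.*

*Proof.* If $v$ reaches the front of a chain, then it reaches the whole back, which has at least $\ell/8$ vertices. The vertex $v$ has at most $\eta$ descendants, and each lies on $O(\log n)$ chains. So $v$ reaches the fronts of $O(\eta\log n/\ell)=O(\mu\ell^2\log n)$ chains. By a Chernoff bound, $O(\mu\log^2 n)$ of these are active in any one batch. The same argument with ancestors bounds the entries for backs.

There are $\tilde O(n/\ell)$ terminals, and each stores $\tilde O(\mu)$ shortcuts in each of $\ell$ batches. By Lemma 3.2(b), there are $O(n\log^2 n)$ shortcuts along chains. ∎

**Lemma 3.5.** *With high probability, whenever two vertices are the ends of a window, their new distance is at most $\ell-\ell/32$.*

*Proof.* Fix the packing. It suffices to consider one window $q_1,\dots,q_\ell$ for each pair of ends, and to take a union bound over pairs.

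Assign each covered vertex of the window to one chain that contains it. By Lemma 3.2(c), at least $\ell/4$ of them lie in the fronts of their chains, or at least $\ell/4$ lie in the backs. The two cases are mirror images, so assume the first. Mark the last $\ell/8$ of these vertices. Every marked vertex has index greater than $\ell/8$. Let $t$ be the number of chains assigned to marked vertices.

Suppose $t\le\ell/32$. Walk along the window. On reaching a marked vertex, move in at most two hops to the last marked vertex assigned to the same chain, and then take the next window edge, if there is one. The move is possible because $F$ is acyclic, so the chain and the window order their common vertices in the same way. Each chain is used at most once, and each unmarked vertex costs at most one hop. The total is at most
$$(\ell-\ell/8)+3t\le\ell-\ell/32 .$$

Now suppose $t>\ell/32$. One of the $t$ chains is active in some batch, except with probability
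$$\left(1-\frac{c\ln n}{\ell^2}\right)^{t\ell}\le n^{-c/32}.$$
Let $q_j$ be a marked vertex assigned to this chain. Except with probability $n^{-c/16}$, some $q_i$ with $i\le\ell/16$ is a terminal. Since $q_i$ reaches $q_j$ within $\ell$ hops, its table entry for the chain is at or before $q_j$. So $q_i$ now reaches $q_j$ in at most three hops. As $j-i>\ell/16$, the new distance is at most $\ell-\ell/16+2\le\ell-\ell/32$. ∎

A path with $k$ edges contains $\lfloor(k+1)/\ell\rfloor$ disjoint windows. By Lemma 3.5, each saves at least $\ell/32-1\ge\ell/64$ hops. The batches take $O(\ell^2)$ passes. Together with Lemmas 3.3 and 3.4, this gives the result of the section.

**Theorem 3.6.** *On an $\eta$-local DAG, Local uses $\tilde O(\ell^2)$ passes and $\tilde O(\mu n)$ space. With high probability, every pair at distance $k$ ends at distance at most $\frac{63}{64}k+\ell$.*

## 4 Shortcutting General Graphs

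We now remove the assumption of locality. Let $\kappa=\lceil\log n\rceil$, and let $R\ge0$ be the least integer with $\eta\kappa^R\ge n$. Set
$$\eta_r=\eta\kappa^{R-r},\qquad \zeta=2+R\,3^R(c\ln n)\sqrt{2\kappa n/\eta},\qquad h=\lceil512\,\ell\zeta\rceil .$$
We have $R=O(\log n/\log\log n)$ and $\ell\sqrt{n/\eta}=\sqrt{n/(\mu\ell)}\le(n/\mu)^{2/5}$. Therefore
$$h+\ell^2\le(n/\mu)^{2/5}\,n^{O(1/\log\log n)}.\tag{1}$$

### 4.1 Algorithm Description

The algorithm has three layers. **Shrink** shortens paths in a DAG of small depth. **Merge** applies it to a DAG with a known topological order. The **main loop** applies Merge to an arbitrary graph.

**Decomposition by counts.** Let $F$ be a DAG of depth at most $2h+1$. At level $0$, all vertices form one subproblem. For $r=0,\dots,R-1$, do the following in all level-$r$ subproblems $X$ at once.

1. Make each vertex a *pivot* independently with probability $p_r=(c\ln n)/\eta_{r+1}$.
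2. For each $v\in X$, find its pivot ancestors and pivot descendants in $X$. Store the corresponding shortcuts.
3. Let $a(v)$ and $d(v)$ be the numbers of these pivots. Split $X$ into level-$(r+1)$ subproblems according to the pair $(a(v),d(v))$.

The values $a(v)/p_r$ and $d(v)/p_r$ estimate the numbers of ancestors and descendants of $v$ in $X$. They play the role of the predictions in [MMNS24]. The decomposition maintains two invariants.

**Invariant 4.1.** *Every subproblem is convex. If $u\preceq v$ lie in the same child of $X$, then they have the same pivot ancestors and the same pivot descendants in $X$.*

**Invariant 4.2.** *With high probability, every level-$r$ subproblem induces an $\eta_r$-local DAG.*

**Shrink.** Compute the decomposition. Then run Local on the disjoint union of the DAGs induced by the level-$R$ subproblems.

**Merge.** The input is a DAG with a stored topological order. For $j=1,\dots,\lceil\log n\rceil$, divide the order into consecutive blocks of $2^j$ vertices. Keep the edges and shortcuts whose ends lie in the same block. Run Shrink on this graph $c\lceil\log n\rceil$ times, adding the new shortcuts after each run.

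**Main loop.** Given an ordered partition of the vertices, call an edge *forward* if it goes to a later set and *backward* if it goes to an earlier set. We use the following lemma, proved in Appendix A.

**Lemma 4.3.** *For any graph and any integer $\Delta\ge1$, an ordered partition can be computed in $O(\Delta\log n)$ passes and $\tilde O(n)$ space such that each edge is backward with probability $O(\log^2 n/\Delta)$. With high probability, the vertices within each set are mutually reachable.*

Choose $\Delta=\Theta(h\log^2 n)$ so that this probability is at most $1/(24(h+1))$. The main loop runs $c\lceil\log n\rceil$ phases. Each phase works on $G$ together with all shortcuts found so far.

1. Compute an ordered partition by Lemma 4.3.
2. Choose a representative in each set. Join it to the other members by shortcuts in both directions.
3. Form a DAG on the representatives by replacing the ends of each forward edge with their representatives. Run Merge on this DAG, using the order of the sets.

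### 4.2 Analysis

**Correctness of the decomposition.** We verify the two invariants.

Suppose $X$ is convex. Along a path in $X$, the set of pivot ancestors can only grow, and the set of pivot descendants can only shrink. If the two ends have equal counts, then both sets are constant along the path. Invariant 4.1 follows by induction.

Invariant 4.2 holds at level $0$ because $\eta_0\ge n$. Suppose $v$ has more than $\eta_{r+1}$ ancestors in its level-$r$ subproblem. Consider the last $\eta_{r+1}$ of them in a fixed topological order. Except with probability $n^{-c}$, one of these is a pivot $x$. By Invariant 4.1, any ancestor $u$ of $v$ in the same child as $v$ satisfies $x\preceq u$. So $u$ is also among the last $\eta_{r+1}$. The argument for descendants is symmetric.

By convexity, every subproblem has depth at most $2h+1$, so step 2 of the decomposition takes $2h+1$ passes. Each vertex has $O(p_r\eta_r+\log n)=O(\log^2 n)$ pivots to record, with high probability. Thus Shrink uses $\tilde O(h+\ell^2)$ passes and $\tilde O(\mu n)$ space.

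**Counting pieces.** Fix a path $P$ in $F$. We follow it through the decomposition. At level $0$, it is a single *live piece*.

Let $Q$ be a live piece in a level-$r$ subproblem $X$. Let $N(Q)$ consist of the vertices of $X$ that are ancestors of the last vertex of $Q$ or descendants of its first vertex. A vertex with both properties is a *bridge*. If some bridge becomes a pivot, then the ends of $Q$ are joined by at most two shortcuts, and $Q$ is *finished*. Otherwise, the nonempty intersections of $Q$ with the children of $X$ become live pieces at level $r+1$. By convexity, they are subpaths.

**Lemma 4.4.** *Condition on the levels before $r$. The expected number of cuts made in $Q$ at level $r$ is at most $p_r|N(Q)|$. The live pieces $Q'$ that it produces satisfy*
$$\mathbb E\sum_{Q'}\sqrt{|N(Q')|}\le3\sqrt{|N(Q)|}.$$

*Proof.* Write $p=p_r$ and $N=N(Q)$. Partition $N$ into the bridges $B$, the remaining ancestors $A$, and the remaining descendants $D$.

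A pivot in $A\cup D$ changes its relation to the vertices of $Q$ at most once along $Q$. A pivot outside $N$ is unrelated to all of them. This bounds the expected number of cuts. In particular, the number $t$ of live pieces produced has $\mathbb E t\le1+p|N|$.

The sets $N(Q')$ are disjoint subsets of $N$. Let $S$ be their union. If $Q$ is finished, then $t=0$ and $S$ is empty. We claim that $\mathbb E|S|\le5/p$. The bridges contribute at most $|B|(1-p)^{|B|}\le1/p$.

For distinct $x,y\in A$, say that $y$ *survives* $x$ if there is a vertex $q\in Q$ with
$$y\preceq q,\qquad (x\preceq y\iff x\preceq q),\qquad (y\preceq x\iff q\preceq x).$$
By Invariant 4.1, a vertex of $A\cap S$ survives every other pivot in $A$.

Two vertices cannot survive each other. Suppose $y$ survives $x$ through $q$, and $x$ survives $y$ through $q'$. No vertex of $Q$ reaches $A$, so $y\not\preceq x$ and $x\not\preceq y$. Hence $x\not\preceq q$ and $y\not\preceq q'$. But $q\preceq q'$ implies $y\preceq q'$, and $q'\preceq q$ implies $x\preceq q$. One of these holds, which is a contradiction.

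Let $e(y)$ count the other vertices of $A$ that $y$ does not survive. Any $i$ vertices of $A$ have $e$-values summing to at least $\binom i2$. So the $i$th smallest value is at least $(i-1)/2$, and
$$\mathbb E|A\cap S|\le\sum_{i\ge1}(1-p)^{(i-1)/2}\le2/p .$$
The same bound holds for $D$, which proves the claim.

Applying Cauchy–Schwarz twice, and using $|S|\le|N|$, gives
$$\mathbb E\sum_{Q'}\sqrt{|N(Q')|}\le\mathbb E\sqrt{t|S|}\le\sqrt{(1+p|N|)\min\{|N|,5/p\}}\le\sqrt{6|N|}.\qquad∎$$

The finished pieces and the live pieces at level $R$ partition the vertices of $P$. Let $Z$ be their total number.

**Lemma 4.5.** $\mathbb E Z\le\zeta$.

*Proof.* Let $\Phi_r$ be the sum of $\sqrt{|N(Q)|}$ over the live pieces at level $r$. Lemma 4.4 gives $\mathbb E\Phi_r\le3^r\sqrt n$.

When Invariant 4.2 holds at level $r$, every live piece has $|N(Q)|\le2\eta_r$. The conditional expected number of cuts at that level is then at most
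$$p_r\sqrt{2\eta_r}\,\Phi_r\le(c\ln n)\sqrt{2\kappa/\eta}\;\Phi_r .$$
There are never more than $n$ cuts, so failures of the invariant add at most $1$ to the expectation. Finally, $Z$ is one more than the number of cuts. Summing over the $R$ levels proves the lemma. ∎

**Reducing the depth.** We can now analyze Merge.

**Lemma 4.6.** *With high probability, Merge reduces the depth of its input to at most $h$. It uses $\tilde O(h+\ell^2)$ passes and $\tilde O(\mu n)$ space.*

*Proof.* First consider one run of Shrink on a DAG of depth at most $2h+1$. Fix a pair at distance $k>h$, and a shortest path $P$ between them.

A finished piece of $P$ can be crossed in two hops. Theorem 3.6 applies to each live piece at level $R$. One edge joins each piece to the next. So, with high probability, the new distance is at most $\frac{63}{64}k+2\ell Z$.

By Markov's inequality, $Z\le2\zeta$ with probability at least $1/2$. Hence, with probability at least $1/3$, the new distance is at most
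$$\tfrac{63}{64}k+4\ell\zeta\le\tfrac{63}{64}k+\tfrac{h}{128}\le\tfrac{127}{128}k .$$
A constant number of such successes brings the distance to at most $h$, and distances never increase. After $c\lceil\log n\rceil$ runs, this has happened for all pairs with high probability.

Now induct on the block size. Blocks of one vertex have depth $0$. A path crosses from the first half of a block to its second half at most once. So if both halves have depth at most $h$, the block has depth at most $2h+1$. The runs of Shrink then restore depth $h$. In total there are $O(\log^2 n)$ runs, which gives the resource bounds. ∎

It remains to analyze the main loop.

**Theorem 4.7.** *For every integer $1\le\mu\le n$, there is an algorithm with $\tilde O(\mu n)$ space and $(n/\mu)^{2/5}n^{O(1/\log\log n)}$ passes that, with high probability, computes a set $H$ of shortcuts for $G$ such that $G\cup H$ has depth at most $(n/\mu)^{2/5}n^{O(1/\log\log n)}$.*

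*Proof.* Consider one phase. After step 2, each edge of the DAG formed in step 3 corresponds to a path of at most three edges. Thus every shortcut that Merge produces is a shortcut for $G$.

Fix a pair at distance $k\ge12(h+1)$ at the start of the phase, and a shortest path between them. Let $b$ be the number of backward edges on this path. They divide it into $b+1$ segments. In each segment, the representative of the first vertex reaches the representative of the last vertex in the DAG. By Lemma 4.6, the segment can be replaced by at most $3h+2$ edges. The new distance is therefore at most $(b+1)(3h+3)$.

By Markov's inequality, $b\le k/(12(h+1))$ with probability at least $1/2$. So, with probability at least $1/3$, the new distance is at most $k/4+3(h+1)\le k/2$. After $c\lceil\log n\rceil$ phases, the depth is at most $12(h+1)$ with high probability.

The algorithm uses $\tilde O(h+\ell^2)$ passes and $\tilde O(\mu n)$ space. The theorem follows from (1). ∎

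## 5 Applications

Set $\mu=1$. All results in this section use $\tilde O(n)$ space and hold with high probability.

**Corollary 5.1.** *The vertices reachable from a source, the strongly connected components, and a topological order of the components can be computed in $n^{2/5+o(1)}$ passes.*

*Proof.* Compute $H$ by Theorem 4.7, and let $L$ be its bound on the depth. Breadth-first search in $G\cup H$ takes $L$ passes.

For the components, run the procedure from the proof of Lemma 4.3 on $G\cup H$, with $\Delta$ and both radii fixed to $L$. In a part of depth at most $L$, a ball of radius $L$ contains every vertex that its center reaches, and likewise in the reverse direction. So no edge becomes backward. Each new part is then convex and again has depth at most $L$. At the end, each set is mutually reachable and no edge is backward. The sets are therefore exactly the components, in topological order. ∎

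Shortcuts do not directly give paths in $G$. Appendix A recovers such paths with $O(\log n)$ component computations.

**Corollary 5.2.** *A tree of input edges that is rooted at a source and spans all vertices reachable from it can be computed in $n^{2/5+o(1)}$ passes.*

**Corollary 5.3.** *A maximum matching in a bipartite graph can be computed in $n^{7/10+o(1)}$ passes.*

*Proof.* Assadi et al. [AJJ+22] show that a $(1-\varepsilon)$-approximate maximum bipartite matching can be found in $O(\varepsilon^{-1}\log n\log\varepsilon^{-1})$ passes and $\tilde O(n)$ space, where the space bound is independent of $\varepsilon$. As they do for exact matching, we follow this with augmentations.

Take $\varepsilon=n^{-7/10}$. At most $n^{3/10}$ augmentations remain. The residual graph is determined by the stream and the stored matching, so Corollary 5.2 finds each augmenting path in $n^{2/5+o(1)}$ passes. ∎

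## 6 Conclusion

This paper showed that directed reachability can be solved in semi-streaming space with polynomially fewer than $\sqrt n$ passes. Estimated counts of ancestors and descendants confine the chain construction to subproblems with few relatives, where its cost depends on that number and not on $n$.

We have not determined the optimal number of passes, which now lies between $\Omega(\log n/\log\log n)$ and $n^{2/5+o(1)}$. If the pass bound in Theorem 3.6 were improved from $\tilde O(\ell^2)$ to $\tilde O(\ell)$, the same decomposition would give $n^{1/3+o(1)}$ passes.

## A Omitted Proofs

*Proof of Lemma 3.3.* There are $O(\ell\log n)$ iterations, so it suffices to implement one in $O(\ell\log\ell)$ passes. Let $\omega(v)=M^8$ if $v\in U$, and $\omega(v)=1$ otherwise. Define
$$f_1(v)=\omega(v),\qquad f_{t+1}(v)=\omega(v)\sum_{\text{edges }(u,v)}f_t(u).$$
Then $f_t(v)$ is the total weight of the $t$-vertex paths that end at $v$. One pass computes $f_{t+1}$ from $f_t$.

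At each vertex $v$, create a Poisson number of tokens with mean $(c\ln n)f_\ell(v)/T$. For $t=\ell-1,\dots,1$, each token moves backward along an incoming edge $(u,v)$ of its current vertex, chosen with probability proportional to $f_t(u)$. Weighted reservoir sampling performs one such step for all tokens in one pass.

The transition probabilities telescope. A token created at $v$ traces a window $P$ ending at $v$ with probability $w(P)/f_\ell(v)$. By Poisson splitting, the windows are drawn with exactly the required distribution. By Lemma 3.2(a) and (b), there are $O(n\log n/\ell)$ tokens, so their paths occupy $O(n\log n)$ words.

The vectors $f_t$ are needed in decreasing order of $t$, which we arrange by standard checkpointing. To list $f_{b-1},\dots,f_a$ given $f_a$, compute the vector at the midpoint, recurse on the upper half, discard that vector, and recurse on the lower half. This takes $O(\ell\log\ell)$ passes and keeps $O(\log\ell)$ vectors.

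All values are at most $M^{9\ell}$, and the recurrence only adds and multiplies nonnegative numbers. Floating-point numbers with $O(\log n)$ bits therefore give any desired inverse-polynomial relative error. There are polynomially many random choices, so the rounded process can be coupled to agree with the exact one with high probability. ∎

*Proof of Lemma 4.3.* We split the vertex set recursively and process all current parts at once. Fix a part $X$, and measure distances in the subgraph it induces.

Sample $\lceil c\ln n\rceil$ vertices of $X$ uniformly with replacement. Call $v$ *out-light* if it reaches at most $2/3$ of the samples within $\Delta$ hops. Define *in-light* symmetrically. With high probability, the out-ball of radius $\Delta$ has size at most $3|X|/4$ at every out-light vertex, and size greater than $|X|/2$ at every other vertex. The same holds for in-balls.

Give the vertices uniformly random distinct ranks. Choose independent uniform radii $\rho,\rho'\in\{1,\dots,\Delta\}$. Split $X$ as follows.

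1. A vertex $v$ joins the *out-cluster* of the lowest-ranked out-light vertex $x$ with $\operatorname{dist}(x,v)\le\rho$, if there is one.
2. A remaining vertex $v$ joins the *in-cluster* of the lowest-ranked in-light vertex $x$ with $\operatorname{dist}(v,x)\le\rho'$, if there is one.
3. The other vertices form the *core*.

Place the in-clusters first, by increasing rank of their centers. Place the core next. Place the out-clusters last, by decreasing rank of their centers. The core becomes a final set, and we recurse on each cluster.

A core vertex is neither out-light nor in-light. So the out-ball of any core vertex meets the in-ball of any other, and the core is mutually reachable. Each cluster has at most $3|X|/4$ vertices, so we may stop after $O(\log n)$ levels. Each level takes $O(\Delta)$ passes, which propagate the samples and the minimum ranks.

Now consider an edge $(u,v)$ inside $X$. If $u$ is in an out-cluster and its distance from the center is less than $\rho$, then $v$ lies in the same or a later out-cluster. Likewise, suppose $v$ is in an in-cluster and its distance to the center is less than $\rho'$. Then $u$ lies in the same or an earlier in-cluster, unless $u$ is in an out-cluster. Hence the edge becomes backward only if $u$ is at distance exactly $\rho$ from the center of its out-cluster, or $v$ is at distance exactly $\rho'$ to the center of its in-cluster.

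List the out-light vertices by increasing distance to $u$. The $i$th can cause the first event only if $\rho$ equals its distance and it has the lowest rank among the first $i$. This has probability at most $1/(i\Delta)$. So the first event has probability $O(\log n/\Delta)$, and the second is symmetric. Summing over the levels proves the lemma. ∎

*Proof of Corollary 5.2.* We use the folklore divide-and-conquer method for offline incremental components, as described in [DMN+26]. Add isolated vertices so that $n$ is a power of two.

Let $G_t$ be the subgraph induced by $\{1,\dots,t\}$. Let $\Pi_t$ consist of its strongly connected components, together with the other vertices as singletons. These partitions become coarser as $t$ grows. Their sets form a laminar family with fewer than $2n$ members, so any collection of the partitions fits in $O(n)$ words. We know $\Pi_0$, and Corollary 5.1 gives $\Pi_n$.

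Suppose $\Pi_t$ is known at all multiples of $2^{j+1}$. For consecutive multiples $a<b$, with midpoint $e$, form a graph whose vertices are the sets of $\Pi_a$ that are not sets of $\Pi_b$. Include an edge for each edge of $G_e$ whose ends lie in different sets of $\Pi_a$ but in the same set of $\Pi_b$. The strongly connected components of this graph determine $\Pi_e$.

Each member of the laminar family, and each input edge, occurs in at most one of these graphs. So a single application of Corollary 5.1 to their disjoint union handles all midpoints. After $\log_2 n$ such steps, we know every $\Pi_t$.

Each non-singleton member $K$ of the family first appears at some time $t$. It is the union of $\{t\}$ and some components of $G_{t-1}$, which we call its children. In one pass, store two edges for each child other than $\{t\}$: one entering it from another child of $K$, and one leaving it to another child of $K$. These exist because $K$ is strongly connected.

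The children other than $\{t\}$ have no cycle among them. Following stored entering edges backward, or stored leaving edges forward, must therefore lead to $\{t\}$. By induction, the $O(n)$ stored edges strongly connect every member of the family.

Finally, consider each component that is reachable from the source and does not contain it. Store one edge that enters it from another reachable component. The stored edges now preserve reachability from the source, and the tree can be extracted in memory. ∎
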